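\documentclass[11pt]{amsart}
\usepackage{amssymb,enumerate,hyperref}
\usepackage[a4paper,margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\meas}{meas}
\DeclareMathOperator{\hgt}{ht}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathbb T}
\newcommand{\CO}{\mathcal O}
\newcommand{\CL}{\mathcal L}
\newcommand{\CA}{\mathcal A}
\newcommand{\CE}{\mathcal E}
\newcommand{\CP}{\mathcal P}
\newcommand{\CV}{\mathcal V}
\newcommand{\fd}{\mathfrak d}
\newcommand{\bx}{\mathbf x}
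\newcommand{\be}{\mathbf e}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}

\title{Prime values of incomplete norm forms at prime arguments}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be the restriction of the norm form of a number field of degree $n$ to an affine subspace of codimension $k$. For $n\ge 4k+3$, we prove the Bateman--Horn asymptotic, saving any power of the logarithm, for $F$ together with any finite family of affine-linear forms with pairwise independent linear parts. In particular, barring local obstructions, $F$ takes infinitely many prime values with all of its $n-k$ variables prime. The main tool is the quantitative concatenation of box norms due to Kravitz, Kuca and Leng.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The infinitude of primes of the form $x^2+y^2$ is the first instance of a classical fact: the norm form of a number field takes infinitely many prime values. The multivariate Bateman--Horn conjecture (see \cite[Appendix A]{DS}) predicts that this fact survives two kinds of restriction. One may discard variables, so that the values become sparse, and one may require the variables to be prime.

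Restrictions of the first kind were treated by Friedlander and Iwaniec \cite{FrI} for $x^2+y^4$ and by Heath-Brown \cite{HB01} for $x^3+2y^3$. Maynard \cite{May} then considered the incomplete norm forms $N(x_1+x_2\alpha+\dots+x_{n-k}\alpha^{n-k-1})$, where $\alpha$ is an algebraic integer of degree $n$. He obtained the expected asymptotic for $n\ge 4k$, and a lower bound for pure fields when $n\ge 22k/7$.

Restrictions of the second kind go back to Fouvry and Iwaniec \cite{FoI} for $x^2+p^2$ and to Heath-Brown and Li \cite{HBL} for $x^2+p^4$. In both results one variable remains free. Green and Sawhney \cite{GS} removed the free variable by counting primes of the form $p^2+dq^2$. Very recently, Achenjang and Woo \cite{AW} extended their theorem to an imaginary quadratic norm form together with any number of linear forms. These last two results concern complete norm forms of degree $2$. We know of no corresponding result for a norm form of degree at least $3$, or for any incomplete norm form.

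This paper imposes both restrictions at once. Fix a number field $K$ of degree $n$, with ring of integers $\CO$ and norm $N$. Fix $\omega_0,\dots,\omega_m\in\CO$ such that $\omega_1,\dots,\omega_m$ are linearly independent over $\Q$, and put
\[
k=n-m,\qquad \omega(\bx)=\omega_0+x_1\omega_1+\dots+x_m\omega_m,\qquad F(\bx)=N(\omega(\bx)).
\]
Fix also affine-linear forms $\psi_1,\dots,\psi_t:\Z^m\to\Z$ whose linear parts are nonzero and pairwise non-proportional. We extend the von Mangoldt function by $\Lambda(-y)=\Lambda(y)$ and $\Lambda(0)=0$, and we define
\[
\mathfrak S=\prod_p\beta_p,\qquad
\beta_p=\Bigl(1-\frac1p\Bigr)^{-t-1}\frac{\#\{\bx\in\F_p^m:(F\psi_1\cdots\psi_t)(\bx)\ne0\}}{p^m},
\]
with the primes taken in increasing order.

\begin{theorem}\label{T: main}
Suppose that $n\ge4k+3$. For every $M>0$, every $X\ge2$ and every convex $\Omega\subseteq[-X,X]^m$,
\[
\sum_{\bx\in\Omega\cap\Z^m}\Lambda(F(\bx))\prod_{j=1}^t\Lambda(\psi_j(\bx))
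=\mathfrak S\vol(\Omega)+O_M\Bigl(\frac{X^m}{(\log X)^M}\Bigr).
\]
The product $\mathfrak S$ converges, and it is positive if every $\beta_p$ is. When $t=0$, the condition $n\ge 4k+1$ suffices.
\end{theorem}

Thus one may adjoin a norm form to the linear systems of Green, Tao and Ziegler \cite{GT,GTZ}, even when its $\asymp X^{n-k}$ values are spread over an interval of length $\asymp X^n$. Taking the $\psi_j$ to be the coordinates gives the following.

\begin{corollary}\label{C: prime arguments}
Suppose that $n\ge4k+3$ and that for each prime $p$ the polynomial $F$ is nonzero at some point of $(\F_p^\times)^m$. Then
\[
\#\{p_1,\dots,p_m\le X\text{ prime}:\ |F(p_1,\dots,p_m)|\text{ is prime}\}\sim\frac{\mathfrak S X^m}{n(\log X)^{m+1}},
\]
where $\mathfrak S>0$ is formed with $\psi_j(\bx)=x_j$.
\end{corollary}

\begin{example}
The norm form of $\Q(\sqrt[3]2)$ equals $1$ at $(1,1,1)$. Hence there are infinitely many primes of the form $p^3+2q^3+4r^3-6pqr$ with $p,q,r$ prime.
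\end{example}

\begin{example}
Let $\alpha^7=2$ and $F(\bx)=N(x_1+x_2\alpha+\dots+x_6\alpha^5)$. Since $F(1,1,1,1,1,1)=63$ and $F(2,1,1,1,1,1)=50$, there is no local obstruction. This form of degree $7$ in $6$ variables therefore takes infinitely many prime values at prime arguments.
\end{example}

\begin{example}
For any $n\ge 4k+3$, let $\alpha^n=\prod_{p\le n+1}p$ and $F(\bx)=N(\sum_{i\le m}x_i\alpha^{i-1})$. If $p\le n+1$, then $F\equiv x_1^n\pmod p$. If $p>n+1$, then $F(x_1,1,\dots,1)$ has fewer than $p-1$ roots modulo $p$. So Corollary \ref{C: prime arguments} applies, and the ratio $m/n$ can be arbitrarily close to $3/4$.
\end{example}

The main step towards Theorem \ref{T: main} is a statement about arbitrary bounded functions. The Gowers norms in it are normalized at scale $X$; see \eqref{E: Gowers}.

\begin{theorem}\label{T: control}
Suppose that $n\ge4k+3$ and $t\ge1$. There exist an integer $s\ge2$ and $c,C>0$ such that for all $X\ge2$, all convex $\Omega\subseteq[-X,X]^m$ and all $1$-bounded $f_1,\dots,f_t:\Z\to\C$ supported on $[-X,X]$,
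\[
\Bigl|\sum_{\bx\in\Omega\cap\Z^m}\Lambda(F(\bx))\prod_{j=1}^tf_j(\psi_j(\bx))\Bigr|
\ll X^m(\log X)^C\Bigl(\min_j\norm{f_j}_{U^s}+X^{-1}\Bigr)^c.
\]
\end{theorem}

The main term is supplied by an exponential sum estimate, in which $\Lambda_z$ denotes the Cram\'er model \eqref{E: Cramer}.

\begin{theorem}\label{T: Fourier}
Suppose that $n\ge4k+1$. For every $M>0$, uniformly in $\vartheta\in\R^m$ and in convex $\Omega\subseteq[-X,X]^m$,
\[
\sum_{\bx\in\Omega\cap\Z^m}(\Lambda-\Lambda_z)(F(\bx))\,e(\vartheta\cdot\bx)\ll_M X^m(\log X)^{-M}.
\]
\end{theorem}

Already for $t=0$, Theorem \ref{T: main} extends Maynard's asymptotic, in the range $n>4k$, from spans of consecutive powers to arbitrary affine subspaces, and it improves the error term. It does not cover his endpoint $n=4k$. For $t\ge1$ it covers neither the quadratic case of \cite{GS,AW} nor $p^3+2q^3$. The constants in Theorems \ref{T: main} and \ref{T: Fourier} are ineffective.

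\section{Proof strategy}

Let $V$ be the $\Q$-span of $\omega_1,\dots,\omega_m$. For this sketch take $\omega_0=0$ and regard the $\psi_j$ as linear forms on $V$. Theorem \ref{T: control} concerns the sum of $w(x)=\one_V(x)\prod_jf_j(\psi_j(x))$ over prime elements $x$ of size $X$. Vaughan's identity leads to bilinear sums $\sum\alpha_a\beta_bw(ab)$, where $a,b$ have sizes $A\le B$ and $AB=X$. After the Cauchy--Schwarz inequality we face
\[
\sum_{a,a'}\Bigl|\sum_{b:\ ab,\,a'b\in V}\ \prod_jf_j(\psi_j(ab))\overline{f_j(\psi_j(a'b))}\Bigr|.
\]
For fixed $(a,a')$, the inner sum counts a linear configuration in a lattice, typically of rank $n-2k$. We eliminate every factor except $f_1(\psi_1(ab))$ by differencing along the kernel of the corresponding linear form. What remains is a box norm of $f_1$ whose boxes depend on $(a,a')$.

A single such norm says little. If $n=4k+3$ and $A=B$, a typical box consists of about $X^{1/2}$ integers scattered through an interval of length $X$. Here we use the idea of Kravitz, Kuca and Leng \cite{KKL}: in an average of box norms, each box may be replaced by the sum of many independently sampled copies, at polynomial cost. It then suffices to prove that these sums are spread evenly over an interval of length $X$. We show in Section \ref{S: concatenation} that this follows from a moment bound for the Fourier transform of the \emph{average} box.

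To get that bound, we detect the condition $ab\in V$ by integrating over a torus of dimension $k$. The weights are chosen so that the sum over $b$ is nonnegative, which lets us smooth the sum over $a$ and apply Poisson summation. The resulting problem is to count pairs $(a',b)$ such that $a'b$ lies in a subspace and $b$ lies in a Bohr set. This Bohr set comes from an $\CO$-module of rank $2$, so its shape is governed by one parameter. The count is carried out in Section \ref{S: equidistribution}. Sections \ref{S: control} and \ref{S: Fourier} use it to prove Theorems \ref{T: control} and \ref{T: Fourier}, and Section \ref{S: main} combines these two theorems.

\subsection{Comparison with previous approaches}

Concatenation theorems originate with Tao and Ziegler \cite{TZ}. The quantitative version that we use is from \cite{KKL}, which builds on Kuca \cite{Kuca}. The plan of controlling Type I and Type II sums by Gowers norms through concatenation, and then invoking Leng's uniformity estimate for the primes, is due to Green and Sawhney \cite{GS}. In their setting the differencing directions are explicit polynomials. Ours are short vectors in varying lattices, for which we have no formula.

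The lattices $\{b:ab,a'b\in V\}$ appear in the work of Heath-Brown \cite{HB01} and Maynard \cite{May}. Much of \cite{May} is devoted to showing that few of them are skewed. We never analyze them individually. The positivity argument that allows this is a form of the classical majorant principle \cite[Chapter 7]{Mon}, and the exponent $1/4$ parallels the one in Vaughan's work on $\alpha p$ modulo $1$ \cite{Vau}.

\section{Definitions and preliminaries}

\subsection{Basic notation}

Implied constants and the positive constants $c,C$ may depend on $K$, the $\omega_i$ and the $\psi_j$. We assume that $X$ is large and put $\CL=\log X$. The notation $Y\lesssim Y'$ means $Y\ll\CL^CY'$. The exponent $C$ here never depends on the arbitrarily large exponents $M,M',\dots$. We write $e(\theta)=e^{2\pi i\theta}$, $[s]=\{1,\dots,s\}$ and $[\pm Y]=[-Y,Y]\cap\Z$.

On $K_\R=K\otimes\R$ we use the norm $|x|=\max_\sigma|\sigma x|$, where $\sigma$ runs over the embeddings of $K$. The letters $a,a',b$ denote elements of $\CO$. Let $\CO^\vee$ be the dual of $\CO$ under the trace form, and let $\T=K_\R/\CO^\vee$. We write $\norm\xi$ for the distance from $\xi$ to $\CO^\vee$, and $\be(\xi)=e(\operatorname{Tr}\xi)$.

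For a $\Q$-subspace $U\subseteq K$ of codimension $\kappa$, let $\T_U\subseteq\T$ be the annihilator of $U\cap\CO$. It is the image of a real subspace of $K_\R$ of dimension $\kappa$. Its cosets carry the Haar probability measure, and
\[
\one_U(x)=\int_{\T_U}\be(\xi x)\,d\xi\qquad(x\in\CO).
\]
As above, $V$ is the span of $\omega_1,\dots,\omega_m$. Put $\CV=(\omega_0+V)\cap\CO$. The set $\omega(\Z^m)$ is a coset of a finite-index subgroup of $V\cap\CO$. Consequently
\begin{equation}\label{E: index}
\one_{\omega(\Z^m)}(x)\text{ is a fixed linear combination of functions }\one_\CV(x)\be(\theta x).
\end{equation}

We need two cutoffs. Fix a Schwartz function $\Psi\ge0$ on $K_\R$ that is at least $1$ on the unit ball and whose Fourier transform is supported in the unit ball. By Poisson summation, for $A\ge1$,
\begin{equation}\label{E: Poisson}
\sum_{a}\Psi(a/A)\be(a\xi)\ll A^n\,\one(\norm\xi\le1/A).
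\end{equation}
For $B\ge1$, let $\mathcal B=\{u\in\CO:|u|\le2B\}$ and $\Phi_B(v)=|\mathcal B\cap(\mathcal B+v)|/|\mathcal B|$. This function is even, takes values in $[0,1]$, is $\gg1$ for $|v|\le B$, and vanishes for $|v|>4B$. For every subgroup $G\le\CO$ and every $\xi\in\T$,
\begin{equation}\label{E: positivity}
\sum_{v\in G}\Phi_B(v)\be(\xi v)=\frac1{|\mathcal B|}\sum_{\mathcal C\in\CO/G}\Bigl|\sum_{u\in\mathcal B\cap\mathcal C}\be(\xi u)\Bigr|^2\ge0.
\end{equation}

For a nonzero integer $y$, let $\tau(y)$ be its number of positive divisors. For nonzero $x\in\CO$, let $\tau_K(x)\le\tau(Nx)^n$ be its number of ideal divisors. For a fixed nonzero $G\in\Z[y_1,\dots,y_d]$ and fixed $l$ we have the standard estimate
\begin{equation}\label{E: divisor}
\sum_{|\mathbf y|\ll X,\ G(\mathbf y)\ne0}\tau(G(\mathbf y))^l\lesssim X^d.
\end{equation}
It follows from Landreau's inequality \cite{Lan}, since the zeros of $G$ modulo $p^e$ have density $\ll\min(p^{-1},p^{-ce})$. We apply it mainly to the restriction of $N$ to a fixed affine subspace. By the unit theorem, a nonzero principal ideal has $O(\CL^n)$ generators of size $O(X)$.

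\subsection{Box norms}

Let $f:\Z\to\C$ be finitely supported. Write $\Delta_hf(y)=f(y)\overline{f(y+h)}$, and let $\Delta_{h_1,\dots,h_s}=\Delta_{h_1}\cdots\Delta_{h_s}$. For finite nonempty multisets $E_1,\dots,E_s$ of integers, the \emph{box norm} is defined by
\[
\norm f_{E_1,\dots,E_s}^{2^s}=\E_{h_1,h_1'\in E_1}\cdots\E_{h_s,h_s'\in E_s}\sum_y\Delta_{h_1'-h_1,\dots,h_s'-h_s}f(y).
\]
The \emph{Gowers norm} at scale $X$ is defined, for $s\ge2$, by
\begin{equation}\label{E: Gowers}
\norm f_{U^s}^{2^s}=X^{-s-1}\sum_{y,h_1,\dots,h_s\in\Z}\Delta_{h_1,\dots,h_s}f(y).
\end{equation}
It is unchanged when $f$ is pushed forward under an injective affine map $\Z\to\Z$. If $f$ is supported on $[\pm CX]$, then $\norm f_{U^s}\ll\norm f_{U^{s+1}}$ and $\norm f_{U^s}^{2^s}\ll X^{-1}\sum_y|f(y)|^{2^s}$.

\begin{theorem}[Kravitz--Kuca--Leng {\cite[Corollary 2.1]{KKL}}, in dimension one]\label{T: KKL}
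Let $s,C_0$ be positive integers, and let $\ell$ be a power of $2$. There exist an integer $u\ge\ell$ and a constant $C$, depending only on these parameters, with the following property. Let $I$ be a finite set, let $H_{ji}\subseteq[\pm C_0Y]$ be symmetric multisets for $j\in[s]$ and $i\in I$, and let $f$ be $1$-bounded and supported on $Y$ consecutive integers. Then
\[
\E_{i\in I}\norm f_{H_{1i},\dots,H_{si}}^{2^s}\ge\delta Y
\quad\Longrightarrow\quad
\E_{i_1,\dots,i_u\in I}\norm f_{E_1,\dots,E_d}^{2^d}\ge C^{-1}\delta^CY.
\]
Here $E_1,\dots,E_d$ lists the sumsets $\sum_{l\in S}H_{ji_l}$, taken with multiplicity, for $j\in[s]$ and $S\subseteq[u]$ with $|S|=\ell$.
\end{theorem}

\subsection{Models for the primes}

Put $z=\exp(\CL^{1/10})$ and $P=\prod_{p<z}p$, and define
\begin{equation}\label{E: Cramer}
\Lambda_z(y)=\frac P{\varphi(P)}\one((y,P)=1).
\end{equation}

\begin{theorem}[Leng]\label{T: Leng}
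For all $s\ge2$ and $M>0$, we have $\norm{(\Lambda-\Lambda_z)\one_{[\pm X]}}_{U^s}\ll_{s,M}\CL^{-M}$.
\end{theorem}

Leng \cite[Section 5]{Leng} proves this with a Siegel-corrected model in place of $\Lambda_z$, using the inverse theorem of \cite{LSS}. The correction is removed by \cite[Theorem 2.5]{TT} and Siegel's theorem. The same form of the estimate is used in \cite{GS}.

For $x\in\CO$, let $\Lambda_K(x)=\log N\mathfrak p$ if $(x)$ is a positive power of a nonzero prime ideal $\mathfrak p$, and let $\Lambda_K(x)=0$ otherwise. Put $\Lambda^*(x)=\Lambda_z(Nx)$. The values $\Lambda_K(x)$ and $\Lambda(Nx)$ differ only if $|Nx|$ is a proper prime power. This happens for at most $X^{n/2+o(1)}\le X^{m-1/4}$ elements of size $O(X)$. We may therefore replace $\Lambda(F(\bx))$ by $\Lambda_K(\omega(\bx))$ in all of our theorems.

We use Brun's sieve in a crude form. Let $r_0=\lfloor\CL^{1/5}\rfloor$ and $\eps_0=2^{-r_0}$, so that $\eps_0\ll_M\CL^{-M}$. Let $\mathcal D$ be the set of products of at most $r_0$ distinct prime ideals dividing $P$. These products have norm $X^{o(1)}$. For $x\ne0$,
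\begin{equation}\label{E: Brun}
\one((Nx,P)=1)=\sum_{\fd\in\mathcal D,\ \fd\mid x}\mu(\fd)+O(\eps_0\tau_K(x)^2).
\end{equation}
Indeed, the error is at most $\tau_K(x)$, and it vanishes unless $\tau_K(x)>2^{r_0}$.

Next let $G\in\Z[y_1,\dots,y_d]$ be fixed and nonzero, with zeros of density $g(p)\ll1/p$ modulo $p$. For convex $\mathcal C\subseteq[-CX,CX]^d$, for $q\le\CL^M$ and for any $\mathbf r$, the fundamental lemma of the sieve gives
\begin{multline}\label{E: sieve}
\#\{\mathbf y\in\mathcal C\cap\Z^d:\mathbf y\equiv\mathbf r\ (\mathrm{mod}\ q),\ (G(\mathbf y),P)=1\}\\
=\one((G(\mathbf r),q)=1)\frac{\vol(\mathcal C)}{q^d}\prod_{p<z,\ p\nmid q}(1-g(p))+O_M(X^d\CL^{-M}).
\end{multline}
One can also derive this from \eqref{E: divisor} and the analogue of \eqref{E: Brun} over $\Z$. Completing the main term then costs at most $\eps_0\prod_{p<z}(1+2g(p))\lesssim\eps_0$.

\begin{lemma}\label{L: Mitsui}
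For convex $\mathcal C\subseteq\{x\in K_\R:|x|\le CX\}$, positive integers $q\le\CL^M$ and $r\in\CO$,
\[
\sum_{x\in\mathcal C\cap(r+q\CO)}(\Lambda_K-\Lambda^*)(x)\ll_MX^n\CL^{-M}.
\]
\end{lemma}

\begin{proof}
Both functions contribute negligibly unless $r$ is coprime to $q$, so assume that it is. Normalize volume so that $\CO$ has covolume $1$, and let $c_K$ be the residue of $\zeta_K$ at $1$. Mitsui's prime number theorem \cite{Mit}, in the form stated in \cite[\S1.2]{Kai}, says that the sum of $\Lambda_K$ is
\[
\frac{\vol(\mathcal C)}{c_K\,|(\CO/q\CO)^\times|}+O_M(X^n\CL^{-M}).
\]
The same formula holds for $\Lambda^*$, by \eqref{E: sieve} with $G=N$. Here we use the consequence
\[
\prod_{p<z}\Bigl(1-\frac1p\Bigr)^{-1}\prod_{\mathfrak p\mid p}\Bigl(1-\frac1{N\mathfrak p}\Bigr)=c_K^{-1}+O_M(\CL^{-M})
\]
of the prime ideal theorem.
\end{proof}

\subsection{Type I and Type II sums}

Let $1\le R\le X^{1/2}$. We call $W:K_\R\to\C$ an \emph{$R$-smooth weight} if it is supported on $\{|u|\le C,\ |Nu|\ge1/R\}$ and its derivatives of each order $j\ge0$ are $O_j(R^j)$. In this case
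\begin{equation}\label{E: inversion}
W(u)=\int\widehat W(\eta)\be(\eta u)\,d\eta,\qquad\widehat W(\eta)\ll_jR^j(1+|\eta|)^{-j}.
\end{equation}
The function $\CL^{-1}W(u)\log|N(Xu)|$ is again an $R$-smooth weight.

For each convex $\Omega\subseteq[-X,X]^m$ there is an $R$-smooth weight $W$ such that
\begin{equation}\label{E: smoothing}
W(\omega(\bx)/X)=\one_\Omega(\bx)\quad\text{for all but }O(R^{-1/n}X^m)\text{ points }\bx\in\Z^m.
\end{equation}
To construct it, multiply a smooth cutoff to the $1/R$-neighborhood of $\omega(\Omega)/X$ by a fixed smooth function of $RN(u)$ that vanishes on $[-1,1]$ and equals $1$ outside $[-2,2]$. An exceptional point lies within $O(X/R)$ of the boundary of $\Omega$ or satisfies $|F(\bx)|\le2X^n/R$. The latter condition confines $x_1$ to $n$ intervals of length $O(R^{-1/n}X)$, because $F$ has leading coefficient $N(\omega_1)\ne0$ in $x_1$.

We now fix a parameter
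\begin{equation}\label{E: kappa}
\kappa\in\{k,k+1\}\quad\text{with}\quad n\ge2k+2\kappa+1.
\end{equation}
We will take $\kappa=k+1$ for Theorem \ref{T: control} and $\kappa=k$ for Theorem \ref{T: Fourier}. Put $D=X^{n-\kappa-1/2}$, and call a pair $A,B\ge1$ \emph{admissible} if
\begin{equation}\label{E: admissible}
AB\asymp X\quad\text{and}\quad X^{k+\kappa/2+1/4}\ll A^n\ll X^{n/2}.
\end{equation}
Let $\CA=\{a:cA\le|\sigma a|\le A\text{ for all }\sigma\}$ for a suitable fixed $c>0$. Fix integral ideals $\mathfrak c$ representing the ideal classes, and a positive integer $q_K$ divisible by all of them. For finitely supported $w:\CO\to\C$, define
\[
T_{\rm I}(w)=\sum_{N\fd\le D}\Bigl|\sum_{x\in\fd}w(x)\Bigr|,\qquad
T_{\rm II}(w)=\sup\Bigl|\sum_{a\in\CA}\sum_{|b|\le B}\alpha_a\beta_bw(ab/q_K)\Bigr|.
\]
The supremum is over admissible pairs and over $1$-bounded coefficients such that $q_K\mid ab$ whenever $\alpha_a\beta_b\ne0$.

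\begin{lemma}\label{L: Vaughan}
If $w$ is supported on $\{|x|\le CX,\ |Nx|\ge X^{n-1/2}\}$, then
\begin{align*}
\sum_x\Lambda_K(x)w(x)&\lesssim T_{\rm I}(w)+T_{\rm I}(w\log|N|)+T_{\rm II}(w),\\
\sum_x\Lambda^*(x)w(x)&\lesssim T_{\rm I}(w)+\eps_0\sum_x|w(x)|\tau_K(x)^2.
\end{align*}
\end{lemma}

\begin{proof}
The second bound follows from \eqref{E: Brun}. For the first, use Vaughan's identity for ideals,
\[
\Lambda_K=\Lambda_{\le}+\mu_\le*\log N-(\mu_\le*\Lambda_\le)*1+\mu_>*(\Lambda_>*1),
\]
where the subscripts compare the norm with $D^{1/2}$. The first term vanishes on the support of $w$. Both convolutions in parentheses are bounded by $\log N\ll\CL$. Since $\log N((x)/\fd)=\log|Nx|-\log N\fd$, the second and third terms are bounded by the Type I sums.

The last term is a sum over factorizations $(x)=\mathfrak{ab}$ with both norms exceeding $D^{1/2}$, and $D^{1/2}\ge X^{k+\kappa/2+1/4}$ by \eqref{E: kappa}. Split both norms dyadically, and call $\mathfrak a$ the factor in the smaller range. Split further according to the representative $\mathfrak c$ for which $\mathfrak{ac}$ is principal. By the unit theorem we can choose one generator $a\in\CA$ of each $\mathfrak{ac}$, where $A^n\asymp N\mathfrak a$. Then $x\mapsto b=q_Kx/a$ is a bijection from $\mathfrak a$ to $q_K\mathfrak c^{-1}\subseteq\CO$. We have $\mathfrak b=b\mathfrak c/q_K$ and $|b|\ll X/A$. Each of the $O(\CL^2)$ pieces is therefore $O(\CL\,T_{\rm II}(w))$.
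\end{proof}

\section{Concatenation along families of lattices}\label{S: concatenation}

This section converts Theorem \ref{T: KKL} into a bound for linear configurations in a family of lattices. The hypotheses involve only sums over the whole family.

\begin{proposition}\label{P: concatenation}
Let $s\ge2$ and $C_1\ge1$ be fixed, and let $\ell$ be a fixed power of $2$. There exist $d\ge2$ and $c>0$ with the following property. Let $B\ge1$, let $Z>0$, and let $f$ be $1$-bounded and supported on $[\pm C_1X]$. For each $i$ in a finite set $I$, suppose that we are given
\begin{enumerate}[\rm(a)]
\item a subgroup $G_i\le\CO$ and a set $\mathcal C_i$ that is empty or a coset of $G_i$;
\item homomorphisms $\pi_{0i},\dots,\pi_{si}:\CO\to\Z$ with $|\pi_{ji}(v)|\le C_1X|v|/B$;
\item $1$-bounded functions $f_{0i}=f,f_{1i},\dots,f_{si}$ such that $\prod_{j=0}^sf_{ji}(\pi_{ji}(v))=0$ for $|v|>B$.
\end{enumerate}
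Define
\[
S_i=\sum_{v\in\mathcal C_i}\prod_{j=0}^sf_{ji}(\pi_{ji}(v)),\qquad
\rho_j(\theta)=\sum_{i\in I}\ \sum_{v\in G_i\cap\ker\pi_{ji}}\Phi_B(v)e(\theta\pi_{0i}(v)),
\]
and assume that
\begin{equation}\label{E: hypothesis}
\rho_j(0)\le Z\quad(0\le j\le s),\qquad\int_0^1\rho_j(\theta)^\ell\,d\theta\le\frac{Z^\ell}X\quad(1\le j\le s).
\end{equation}
Then $\sum_i|S_i|\ll XZ\norm f_{U^d}^c$.
\end{proposition}

\begin{proof}
Write $\sum_i|S_i|=\delta XZ$, and assume that $\delta>0$. Let $\rho_{ji}$ be the $i$th summand of $\rho_j$, which is nonnegative by \eqref{E: positivity}, and put $Z_{ji}=\rho_{ji}(0)$.

\smallskip
\textbf{Step 1: Passing to an average of box norms.}
Let $\CP_i=\{v\in\mathcal C_i:|v|\le(4s+1)B\}$. Cover $\CP_i$ by $O(1)$ sets of diameter at most $B$, and take differences within each set. This shows that every fiber of $\pi_{ji}$ on $\CP_i$ has $O(Z_{ji})$ elements. As $\pi_{ji}$ takes $O(X)$ values on $\CP_i$, we get
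\begin{equation}\label{E: fibers}
|\CP_i|\ll XZ_{ji}\qquad(0\le j\le s).
\end{equation}
Since $|S_i|\le|\CP_i|$, the total $\Sigma=\sum_i|\CP_i|$ satisfies $\delta XZ\le\Sigma\ll XZ$. In particular $\delta\ll1$. From now on, $\E_i$ denotes the average in which the index $i$ is repeated $|\CP_i|$ times. Thus $\E_i|S_i|/|\CP_i|\gg\delta$.

For $j\in[s]$, let $\widetilde H_{ji}$ be the multiset on $G_i\cap\ker\pi_{ji}$ with multiplicities $|\mathcal B|\Phi_B(v)$. Its image $H_{ji}$ under $\pi_{0i}$ is a symmetric multiset in $[\pm4C_1X]$. By (c),
\[
S_i=\sum_{v\in\CP_i}\ \E_{v_1\in\widetilde H_{1i}}\cdots\E_{v_s\in\widetilde H_{si}}\ \prod_{j=0}^sf_{ji}(\pi_{ji}(v+v_1+\dots+v_s)).
\]
For $j\ge1$, the $j$th factor does not depend on $v_j$. Applying the Cauchy--Schwarz inequality $s$ times, we bound the $2^s$th power of the modulus of the inner average by $\mathcal G_i(\pi_{0i}(v))$, where
\[
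\mathcal G_i(y)=\E_{h_1,h_1'\in H_{1i}}\cdots\E_{h_s,h_s'\in H_{si}}\Delta_{h_1'-h_1,\dots,h_s'-h_s}f(y+h_1+\dots+h_s)\ge0.
\]
The sum of $\mathcal G_i$ over $\Z$ is $\norm f_{H_{1i},\dots,H_{si}}^{2^s}$. H\"older's inequality and the bound for the fibers of $\pi_{0i}$ give
\[
\Bigl(\frac{|S_i|}{|\CP_i|}\Bigr)^{2^s}\ll\frac{Z_{0i}}{|\CP_i|}\norm f_{H_{1i},\dots,H_{si}}^{2^s}.
\]
Take square roots, average over $i$, and apply the Cauchy--Schwarz inequality. Since $\E_iZ_{0i}/|\CP_i|\le Z/\Sigma\le1/(\delta X)$, the outcome is
\[
\E_i\norm f_{H_{1i},\dots,H_{si}}^{2^s}\gg\delta^{2^s+1}X.
\]

\smallskip
\textbf{Step 2: Concatenating.}
Apply Theorem \ref{T: KKL}. We always have $\norm f_{E_1,\dots,E_d}^{2^d}\ll X$, so a proportion $\gg\delta^C$ of the tuples $(i_1,\dots,i_u)$ satisfies
\begin{equation}\label{E: concatenated}
\norm f_{E_1,\dots,E_d}^{2^d}\gg\delta^CX.
\end{equation}
The uniform distribution on $H_{ji}$ has Fourier transform $\rho_{ji}/Z_{ji}\ge0$. By Fourier inversion, the largest point mass of the uniform distribution on $\sum_{l\in S}H_{ji_l}$ is at most
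\[
\int_0^1\prod_{l\in S}\frac{\rho_{ji_l}(\theta)}{Z_{ji_l}}\,d\theta.
\]
By \eqref{E: fibers}, we have $\E_i\rho_{ji}/Z_{ji}\ll X\rho_j/\Sigma\le\rho_j/(\delta Z)$. The indices $i_l$ are independent, so \eqref{E: hypothesis} shows that the last integral has expectation $O(\delta^{-\ell}/X)$. By Markov's inequality, there is a tuple satisfying \eqref{E: concatenated} for which all point masses of all of $E_1,\dots,E_d$ are at most $T/X$, where $T\ll\delta^{-C-\ell}$.

\smallskip
\textbf{Step 3: Enlarging the boxes.}
Let $\nu_l$ be the distribution of $h'-h$ for independent $h,h'\in E_l$. Then $\nu_l\le T/X$, and
\[
\norm f_{E_1,\dots,E_d}^{2^d}=\sum_{h_1,\dots,h_d}\nu_1(h_1)\cdots\nu_d(h_d)\sum_y\Delta_{h_1,\dots,h_d}f(y).
\]
For fixed $h_1,\dots,h_{d-1}$, the sum over $h_d$ and $y$ is nonnegative. We may therefore replace $\nu_1,\dots,\nu_{d-1}$ by the constant $T/X$. Since $d\ge2$, the sum over $h_1$ and $y$ is now the squared modulus of a sum, and we may replace $\nu_d$ as well. Hence $\delta^CX\ll T^dX\norm f_{U^d}^{2^d}$, which proves the proposition.
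\end{proof}

\section{Equidistribution estimates}\label{S: equidistribution}

The aim of this section is Proposition \ref{P: mean value}. It will verify \eqref{E: hypothesis} for the Type II sums, and it will also handle the minor arcs in Theorem \ref{T: Fourier}.

Define the \emph{height} of $\xi\in\T$ at scale $X$ by
\[
\hgt(\xi)=\min_{q\in\CO\setminus\{0\}}\max(|q|,X\norm{q\xi})\ge1.
\]
The element $Nq/q$ lies in $\CO$ and has size at most $|q|^{n-1}$. Hence
\begin{equation}\label{E: rational}
\hgt(\xi)\le Q\quad\Longrightarrow\quad\norm{q_0\xi}\le Q^n/X\text{ for some integer }1\le q_0\le Q^n.
\end{equation}
Choose a representative of $\xi$ in $K_\R$, and consider the lattice
\[
\mathcal M_\xi=\{(q,X(q\xi-\gamma)):q\in\CO,\ \gamma\in\CO^\vee\}\subseteq K_\R^2
\]
with the maximum norm. It is an $\CO$-module of covolume $\asymp X^n$. The following lemma records the standard fact that its successive minima come in two groups of $n$.

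\begin{lemma}\label{L: lattice}
Let $H=\hgt(\xi)$. Then $H\ll X^{1/2}$. There exist a positive integer $q^*$ depending only on $K$, and vectors $u_1,u_2\in\mathcal M_\xi$, with the first coordinate of $u_1$ nonzero, such that every $v\in\mathcal M_\xi$ satisfies
\[
q^*v=c_1u_1+c_2u_2,\qquad c_1,c_2\in\CO,\quad|c_1|\ll|v|/H,\quad|c_2|\ll|v|H/X.
\]
The number of nonzero $v\in\mathcal M_\xi$ with $|v|\le Y$ is $\ll(Y/H)^n+(Y^2/X)^n$.
\end{lemma}

\begin{proof}
Let $\lambda_1\le\dots\le\lambda_{2n}$ be the successive minima, and let $u_1$ be a shortest nonzero vector. Minkowski's theorem gives $\lambda_1\ll X^{1/2}$. Nonzero vectors with first coordinate $0$ have length $\gg X$, so $u_1$ is not of this kind and $\lambda_1=H$.

Let $o_1,\dots,o_n$ be an integral basis of $\CO$. The vectors $o_lu_1$ are independent, so $\lambda_n\asymp H$. Among any $n+1$ independent vectors one lies outside $Ku_1$, so we may choose $u_2\notin Ku_1$ with $|u_2|\le\lambda_{n+1}$. The $2n$ vectors $o_lu_1,o_lu_2$ are independent, whence $\lambda_{2n}\asymp\lambda_{n+1}\asymp|u_2|$. Minkowski's second theorem now gives $|u_2|\asymp X/H$.

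The product of the lengths of these $2n$ vectors is comparable to the covolume. By Hadamard's inequality they generate a sublattice of bounded index, and Cramer's rule gives the bounds for $c_1,c_2$. Finally, the number of nonzero vectors of length at most $Y$ is zero for $Y<H$, and is $\ll(Y/H)^n(1+YH/X)^n$ otherwise.
\end{proof}

In the next two lemmas it matters that the implied constants do not depend on $U$.

\begin{lemma}[Points of small height on a subtorus]\label{L: measure}
Let $U\subseteq K$ be a subspace of codimension $l$. For all $\theta\in\T$ and $H\ge1$,
\[
\meas\{\xi\in\theta+\T_U:\hgt(\xi)\le H\}\ll H^{2l+1/2}X^{-l}.
\]
\end{lemma}

\begin{proof}
If $q\in\CO$ and $0<|q|\le H$, then $H^{1-n}\le|\sigma q|\le H$ for every $\sigma$. Call $\upsilon\in K_\R$ the \emph{shape} of $q$ if each $\sigma\upsilon$ is the power of $2$ with $\sigma\upsilon\le|\sigma q|<2\sigma\upsilon$. There are $\ll(\log2H)^n\ll H^{1/2}$ shapes. Fix one, and let $\CE$ be the set of $\xi\in\theta+\T_U$ such that $\norm{q\xi}\le H/X$ for some $q$ of shape $\upsilon$ with $|q|\le H$.

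Suppose that $\zeta\in K_\R$ and that $\xi$ and $\xi+\zeta$ both lie in $\CE$, with witnesses $q$ and $q'$. Then
\[
\norm{qq'\zeta}\le|q|\,\norm{q'(\xi+\zeta)}+|q'|\,\norm{q\xi}\le2H^2/X.
\]
On the other hand, $|\upsilon^2\zeta|\le|qq'\zeta|\le4|\upsilon^2\zeta|$. Let $10c_0$ be the length of a shortest nonzero element of $\CO^\vee$. If $|\upsilon^2\zeta|\le c_0$, then $\norm{qq'\zeta}=|qq'\zeta|$, and so $|\upsilon^2\zeta|\le2H^2/X$.

Equip the $l$-dimensional real subspace covering $\T_U$ with the norm $\zeta\mapsto|\upsilon^2\zeta|$. A maximal $3H^2/X$-separated subset of its ball of radius $c_0/2$ has at least $(c_0X/6H^2)^l$ points, by comparison of volumes. The translates of $\CE$ by these points are disjoint subsets of $\theta+\T_U$. Hence $\meas(\CE)\ll(H^2/X)^l$.
\end{proof}

\begin{lemma}[Products in a subspace]\label{L: products}
Let $U\subseteq K$ have codimension $l<n/2$. For $Y_1,Y_2\ge1$,
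\[
\#\{(a,b):0<|a|\le Y_1,\ 0<|b|\le Y_2,\ ab\in U\}\ll(Y_1Y_2)^{n-l}.
\]
\end{lemma}

\begin{proof}
We may assume that $Y_1\le Y_2$ and that $Y=Y_1Y_2$ is large. In this proof, heights are taken at scale $Y$. Detecting the condition $ab\in U$ with $\T_U$ and applying \eqref{E: Poisson} in $b$, we bound the count by a constant times
\[
Y_2^n\int_{\T_U}\#\{a:0<|a|\le Y_1,\ Y\norm{a\xi}\le Y_1\}\,d\xi.
\]
Since $\hgt(\xi)Y_1\ll Y$, Lemma \ref{L: lattice} bounds the integrand by $O((Y_1/\hgt(\xi))^n)$. By Lemma \ref{L: measure}, the total is $\ll Y^{n-l}\sum_HH^{2l+1/2-n}$, where $H\ge1$ runs over powers of $2$. This sum converges.
\end{proof}

We now combine these lemmas, with $\kappa$ as in \eqref{E: kappa}.

\begin{proposition}\label{P: mean value}
Let $(A,B)$ be admissible, let $U\subseteq K$ have codimension $\kappa$, and let $Q>0$. Let $\CE$ be a measurable subset of a coset of $\T_V$ on which $\hgt\ge Q$.
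\begin{enumerate}[\rm(i)]
\item Let $\mathcal N(\xi)$ be the number of pairs $(a',b)$ with
\[
0<|a'|\le A,\qquad|b|\le4B,\qquad a'b\in U,\qquad\norm{b\xi}\le1/A.
\]
Then $\int_\CE\mathcal N(\xi)\,d\xi\ll X^{n-k-\kappa}Q^{-1/2}$.
\item For any $\theta'\in\T$, the quantities
\[
\mathcal K(a,a')=\int_\CE\ \sum_{b:\ a'b\in U}\Phi_B(b)\be((\xi a-\theta'a')b)\,d\xi
\]
are nonnegative, and $\sum_{a,a'\in\CA}\mathcal K(a,a')\ll A^nX^{n-k-\kappa}Q^{-1/2}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $H=\hgt(\xi)$, and let $q_1\ne0$ and $q_2$ be the first coordinates of the vectors $u_1,u_2$ from Lemma \ref{L: lattice}. Each $b$ counted by $\mathcal N(\xi)$ is the first coordinate of a vector in $\mathcal M_\xi$ of length $O(B)$. Thus
\[
q^*b=c_1q_1+c_2q_2,\qquad|c_1|\ll B/H,\qquad|c_2|\ll H/A.
\]
There are $\ll(1+H/A)^n$ choices of $c_2$. For fixed $a'$ and $c_2$, any two values of $c_1$ with $a'b\in U$ differ by an element $c'$ satisfying $|c'|\ll B/H$ and $a'c'\in q_1^{-1}U$. There are $O(A^n)$ pairs $(a',c')$ with $c'=0$. By Lemma \ref{L: products} applied to $q_1^{-1}U$, there are $O((X/H)^{n-\kappa})$ other pairs. Therefore
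\begin{align*}
\mathcal N(\xi)&\ll(1+H/A)^n\bigl(A^n+(X/H)^{n-\kappa}\bigr)\\
&\ll X^{n/2}+X^{n-\kappa}H^{\kappa-n}+X^{n-\kappa/2}A^{-n}\\
&\ll X^{n-\kappa}\bigl(H^{\kappa-n}+X^{-k-1/4}\bigr).
\end{align*}
The second line uses $A,H\ll X^{1/2}$, and the third uses \eqref{E: kappa} and \eqref{E: admissible}. Splitting $\CE$ dyadically by height and using Lemma \ref{L: measure}, we obtain
\[
\int_\CE\mathcal N(\xi)\,d\xi\ll X^{n-k-\kappa}\Bigl(\sum_{H\ge\max(1,Q)}H^{2k+\kappa+1/2-n}+X^{-1/4}\Bigr).
\]
The dyadic sum is $O(Q^{-1/2})$. Also $X^{-1/4}\ll Q^{-1/2}$ unless $\CE$ is empty. This proves (i).

For (ii), nonnegativity for all $a,a'\in\CO$ follows from \eqref{E: positivity}. We may therefore extend the sum over $a$ to all of $\CO$ with the weight $\Psi(a/A)$. Performing this sum first and applying \eqref{E: Poisson} gives the bound $O(A^n\int_\CE\mathcal N)$, and (i) finishes the proof.
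\end{proof}

\section{Proof of Theorem \ref{T: control}}\label{S: control}

In this section $\kappa=k+1$, so $D=X^{m-3/2}$. Note that $m\ge3$. Fix homomorphisms $\phi_0,\dots,\phi_r:\CO\to\Z$ with trivial common kernel, such that $\phi_0$ and $\phi_j$ are linearly independent on $V$ for each $j\ge1$. Put $V_j=V\cap\ker\phi_j$, which is a subspace of codimension $\kappa$ in $K$. A \emph{product weight} is a function on $\CO$ of the form
\[
w(x)=\one(x\in x_0+V)\prod_{j=0}^rg_j(\phi_j(x)),
\]
where $x_0\in\CO$ and the $g_j$ are $1$-bounded and supported on $[\pm CX]$. The product of the $g_j(\phi_j(x))$ vanishes unless $|x|\ll X$.

We will twice use the following bound. If $j\ge1$ and $|\alpha_x|\le\tau_K(x)$, then
\begin{equation}\label{E: L2}
\int_0^1\Bigl|\sum_{x\in V_j\cap\CO,\ 0<|x|\ll X}\alpha_xe(\theta\phi_0(x))\Bigr|^2d\theta\lesssim X^{2m-3}.
\end{equation}
Indeed, each fiber of $\phi_0$ contains $O(X^{m-2})$ of these points $x$. So Parseval's identity and the Cauchy--Schwarz inequality bound the integral by $O(X^{m-2}\sum_x\tau_K(x)^2)$, and \eqref{E: divisor} applies.

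\begin{lemma}[Type I]\label{L: type I}
There exist $s$ and $c>0$ such that $T_{\rm I}(w)\lesssim X^m\norm{g_0}_{U^s}^c$ for every product weight $w$.
\end{lemma}

\begin{proof}
We use Proposition \ref{P: concatenation} with $I=\{\fd:N\fd\le D\}$, $G_\fd=V\cap\fd$, $\mathcal C_\fd=(x_0+V)\cap\fd$, $\pi_{j\fd}=\phi_j$ and $B\asymp X$. In $\rho_j$, the term $v=0$ contributes $O(D)$. A nonzero $v\in V_j$ has coefficient at most $\tau_K(v)$. Hence $\rho_j(0)\lesssim X^{m-1}$ by \eqref{E: divisor}. For $j\ge1$, \eqref{E: L2} gives $\int\rho_j^2\lesssim D^2+X^{2m-3}\ll X^{2m-3}$. Thus \eqref{E: hypothesis} holds with $\ell=2$ and some $Z\lesssim X^{m-1}$.
\end{proof}

\begin{lemma}[Type II]\label{L: type II}
There exist $s$ and $c>0$ such that $T_{\rm II}(w)\lesssim X^m\norm{g_0}_{U^s}^c$ for every product weight $w$.
\end{lemma}

\begin{proof}
On $q_K\CO$, the function $w(\cdot/q_K)$ agrees with the product weight obtained by dilating $x_0$ and the $g_j$. Dilation preserves Gowers norms, so it suffices to bound $T=\sum_{a\in\CA}\sum_{|b|\le B}\alpha_a\beta_bw(ab)$. Enlarging $B$ by a constant factor, we may assume that $\prod_jg_j(\phi_j(av))=0$ whenever $a\in\CA$ and $|v|>B$. By the Cauchy--Schwarz inequality,
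\begin{equation}\label{E: CS}
|T|^2\ll B^n\sum_{a,a'\in\CA}\Bigl|\sum_{v\in\CO}w(av)\overline{w(a'v)}\Bigr|.
\end{equation}
We apply Proposition \ref{P: concatenation} with $I=\CA^2$ and $G_{(a,a')}=\{v:av,a'v\in V\}$. The distinguished homomorphism is $v\mapsto\phi_0(av)$. The others are $v\mapsto\phi_j(a'v)$ for $j\ge0$ and $v\mapsto\phi_j(av)$ for $j\ge1$.

Put $Z_0=A^nX^{n-2k-1}$, and let $\rho$ be the function attached to any one of these homomorphisms. Exchanging $a$ and $a'$ if necessary, we have
\[
\rho(0)=\sum_{a,a'\in\CA}\sum_v\Phi_B(v)\one_V(av)\one_{V_j}(a'v)\ll Z_0
\]
by Proposition \ref{P: mean value}(ii) with $\CE=\T_V$, $U=V_j$, $\theta'=0$ and $Q=1$.

We claim that for each homomorphism other than the distinguished one, and for $1\le Q\le X^{1/2}$,
\begin{equation}\label{E: claim}
\rho(\theta)\ll Z_0Q^{-1/2}\quad\text{outside a set of measure }\lesssim Q^{2n}/X.
\end{equation}
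Granting this, let $\ell>4n$ be a power of $2$. Since $0\le\rho\le\rho(0)$, summing over dyadic $Q$ gives
\[
\int_0^1\rho^\ell\lesssim Z_0^\ell\Bigl(X^{-\ell/4}+X^{-1}\sum_QQ^{2n-\ell/2}\Bigr)\ll Z_0^\ell/X.
\]
So \eqref{E: hypothesis} holds with some $Z\lesssim Z_0$. Then \eqref{E: CS} yields $|T|^2\lesssim B^nXZ_0\norm{g_0}_{U^s}^c$, which suffices because $B^nXZ_0\asymp X^{2m}$. It remains to prove \eqref{E: claim}.

\smallskip
\textbf{The homomorphisms $\phi_j(a'v)$.}
Write $\phi_0(x)=\operatorname{Tr}(\gamma x)$ with $\gamma\in\CO^\vee$. Then
\[
\rho(\theta)=\sum_{a,a'\in\CA}\int_{\theta\gamma+\T_V}\ \sum_{v:\ a'v\in V_j}\Phi_B(v)\be(\xi av)\,d\xi.
\]
By Proposition \ref{P: mean value}(ii), this is $O(Z_0Q^{-1/2})$ unless $\theta\gamma+\T_V$ contains a point $\xi$ of height less than $Q$. Fix $x_1\in V\cap\CO$ with $\phi_0(x_1)\ne0$. For such a point $\xi$ we have $\be(\xi x_1)=e(\theta\phi_0(x_1))$. By \eqref{E: rational}, there is an integer $1\le q_0\le Q^n$ such that $q_0\phi_0(x_1)\theta$ is within $O(Q^n/X)$ of an integer. These $\theta$ form a set of measure $O(Q^{2n}/X)$.

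\smallskip
\textbf{The homomorphisms $\phi_j(av)$ with $j\ge1$.}
Here
\[
\rho(\theta)=\sum_{a\in\CA}\ \sum_{v:\ av\in V_j}\Phi_B(v)\,\mathcal R(v)\,e(\theta\phi_0(av)),\qquad
\mathcal R(v)=\#\{a'\in\CA:a'v\in V\}.
\]
The term $v=0$ is $O(A^{2n})$, which is $O(Z_0X^{-1/2})$ because $n\ge4k+3$. By \eqref{E: Poisson}, we have $\mathcal R(v)\ll A^n\meas\{\xi\in\T_V:\norm{v\xi}\le1/A\}$. Let $\CE=\{\xi\in\T_V:\hgt(\xi)>Q\}$. By Lemma \ref{L: measure}, we can write $\mathcal R=\mathcal R'+\mathcal R''$ with
\[
0\le\mathcal R'(v)\ll A^nQ^{2k+1/2}X^{-k},\qquad
0\le\mathcal R''(v)\ll A^n\meas\{\xi\in\CE:\norm{v\xi}\le1/A\}.
\]
By Proposition \ref{P: mean value}(i), the contribution of $\mathcal R''$ is $O(Z_0Q^{-1/2})$ for every $\theta$.

Let $\rho'$ be the contribution of $\mathcal R'$ with $v\ne0$, and group its terms according to $x=av$. Each $x$ arises $\lesssim\tau_K(x)$ times. So \eqref{E: L2} gives
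\[
\int_0^1|\rho'|^2\lesssim A^{2n}Q^{4k+1}X^{2m-2k-3}=Q^{4k+1}Z_0^2/X.
\]
By Chebyshev's inequality, $|\rho'|\le Z_0Q^{-1/2}$ outside a set of measure $\lesssim Q^{4k+2}/X$. This proves \eqref{E: claim}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T: control}]
By symmetry, it suffices to prove the bound in terms of $f_1$. For $1\le j\le t$, extend the linear part of $\psi_j$ from $V$ to $K$ and clear denominators. This gives a homomorphism $\phi_{j-1}:\CO\to\Z$ such that $\phi_{j-1}(\omega(\bx))$ is an injective integer affine function of $\psi_j(\bx)$. Pushing $f_j$ forward, we get $f_j(\psi_j(\bx))=g_{j-1}(\phi_{j-1}(\omega(\bx)))$ and $\norm{g_0}_{U^s}=\norm{f_1}_{U^s}$.

Adjoin $n$ linearly independent homomorphisms $\phi_t,\dots,\phi_{t+n-1}$, each independent of $\phi_0$ on $V$. Every character $\be(\xi x)$ is a product of functions of these $n$ homomorphisms. On the region $|x|\ll X$ we may truncate those functions to $[\pm CX]$.

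Take $W$ as in \eqref{E: smoothing}, and put
\[
w(x)=W(x/X)\one_{\omega(\Z^m)}(x)\prod_{j=0}^{t-1}g_j(\phi_j(x)).
\]
By \eqref{E: index} and \eqref{E: inversion}, both $w$ and $w\log|N|$ are superpositions of product weights with the same $g_0$, of total mass $\lesssim R^C$. Lemmas \ref{L: Vaughan}, \ref{L: type I} and \ref{L: type II} give
\[
\sum_{\bx\in\Omega\cap\Z^m}\Lambda_K(\omega(\bx))\prod_jf_j(\psi_j(\bx))\lesssim X^m\bigl(R^{-1/n}+R^C\norm{f_1}_{U^s}^c\bigr).
\]
The theorem follows on taking $R=\max(1,(\norm{f_1}_{U^s}+X^{-1})^{-c'})$ for small $c'>0$.
\end{proof}

By the second part of Lemma \ref{L: Vaughan} and \eqref{E: divisor}, the same proof applies to $\Lambda^*$. Thus Theorem \ref{T: control} remains true with $\Lambda_z(F(\bx))$ in place of $\Lambda(F(\bx))$, provided that $X^{-1}$ is replaced by $\eps_0$.

\section{Proof of Theorem \ref{T: Fourier}}\label{S: Fourier}

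In this section $\kappa=k$, so $D=X^{m-1/2}$. The function $e(\vartheta\cdot\bx)$ is a unimodular constant times a character of $\omega(\bx)$. By \eqref{E: index} and \eqref{E: smoothing}, it therefore suffices to prove that
\[
\sum_x(\Lambda_K-\Lambda^*)(x)W(x/X)\one_\CV(x)\be(\theta x)\ll X^m\CL^{-M}
\]
for all $\theta\in\T$ and all $R$-smooth weights $W$, where $R$ is a fixed power of $\CL$. We have
\[
\one_\CV(x)\be(\theta x)=\int_{\theta+\T_V}\chi(\xi)\be(\xi x)\,d\xi,\qquad\chi(\xi)=\be((\theta-\xi)\omega_0).
\]
Let $Q$ be a much larger fixed power of $\CL$. The \emph{minor arcs} $\CE$ consist of the points of $\theta+\T_V$ of height greater than $Q$. The remaining points form the \emph{major arcs}.

\smallskip
\textbf{Step 1: The major arcs.}
These have measure $O(Q^{2k+1/2}X^{-k})$ by Lemma \ref{L: measure}. If $\xi$ lies on them, \eqref{E: rational} shows that $W(x/X)\be(\xi x)$ is the product of a function of period $q_0\le Q^n$ and a function with Lipschitz constant $O((R+Q^n)/X)$. Split the sum over $x$ into classes modulo $q_0$ and into cubes whose side is $X$ divided by a large power of $\CL$. Lemma \ref{L: Mitsui} then gives
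\[
\sum_x(\Lambda_K-\Lambda^*)(x)W(x/X)\be(\xi x)\ll_{M'}X^n\CL^{-M'}
\]
for every $M'$. The major arcs are therefore acceptable.

On the minor arcs we treat $\Lambda_K$ and $\Lambda^*$ separately, by applying Lemma \ref{L: Vaughan} to
\[
w(x)=W(x/X)\int_\CE\chi(\xi)\be(\xi x)\,d\xi.
\]
Since $|w|\ll\one_\CV+Q^{2k+1/2}X^{-k}$, the term involving $\eps_0$ is acceptable by \eqref{E: divisor}.

\smallskip
\textbf{Step 2: Type I sums.}
Consider the ideals with $A^n\le N\fd<2A^n$, where $1\le A^n\le D$. By Poisson summation and \eqref{E: inversion},
\[
\sum_{x\in\fd}W(x/X)\be(\xi x)\ll R^C(X/A)^n\sum_{\gamma\in\fd^{-1}\CO^\vee}(1+X|\xi-\gamma|)^{-2n-1}.
\]
By Minkowski's theorem, each $\fd$ contains an element $a$ with $0<|a|\ll A$. A given $a$ serves only $O(1)$ ideals, since $(a)\fd^{-1}$ has bounded norm. For $Y\ge1$, a pair $(\fd,\gamma)$ with $X|\xi-\gamma|\le Y$ gives the nonzero vector $(a,Xa(\xi-\gamma))\in\mathcal M_\xi$ of length $O(AY)$. By Lemma \ref{L: lattice}, the number of such pairs is
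\[
\ll(AY/\hgt(\xi))^n+(A^2Y^2/X)^n.
\]
Summing over dyadic $Y$, we see that these ideals contribute $O(R^C(X^n\hgt(\xi)^{-n}+A^n))$ in absolute value. Now sum over dyadic ranges of $N\fd$ and integrate over $\CE$ using Lemma \ref{L: measure}. This gives
\[
T_{\rm I}(w)\lesssim R^C(X^mQ^{-1/2}+D).
\]
The same bound holds for $w\log|N|$.

\smallskip
\textbf{Step 3: Type II sums.}
Let $\CE'$ be a subset of a coset $\theta'+\T_V$ on which $\hgt\ge Q'$. Let $g(x)=\int_{\CE'}\chi'(\xi)\be(\xi x)\,d\xi$ with $|\chi'|\le1$. By the Cauchy--Schwarz inequality and \eqref{E: positivity},
\begin{align*}
\Bigl|\sum_{a\in\CA}\sum_{|b|\le B}\alpha_a\beta_bg(ab)\Bigr|^2
&\ll B^n\sum_b\Phi_B(b)\Bigl|\sum_{a\in\CA}\alpha_ag(ab)\Bigr|^2\\
&\le B^n\sum_{a,a'\in\CA}\int_{\CE'}\int_{\CE'}\sum_b\Phi_B(b)\be((\xi a-\xi'a')b)\,d\xi'\,d\xi.
\end{align*}
The integrand is nonnegative, so we may let $\xi'$ range over all of $\theta'+\T_V$. The double integral then becomes $\mathcal K(a,a')$ with $U=V$. By Proposition \ref{P: mean value}(ii),
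\begin{equation}\label{E: bilinear}
\sum_{a\in\CA}\sum_{|b|\le B}\alpha_a\beta_bg(ab)\ll X^m(Q')^{-1/4}.
\end{equation}

To apply this to $w(ab/q_K)$, expand $W$ by \eqref{E: inversion}. For each $\eta$, substitute $\xi=q_K\widetilde\xi-\eta/X$. The map $\widetilde\xi\mapsto\xi$ takes a coset of $\T_V$ onto $\theta+\T_V$ and preserves measure. Directly from the definition, $\hgt(\xi)\le(q_K+|\eta|)\hgt(\widetilde\xi)$. So \eqref{E: bilinear} applies with $Q'=Q/(q_K+|\eta|)$, and integration in $\eta$ gives
\[
T_{\rm II}(w)\ll R^CX^mQ^{-1/4}.
\]
Taking $Q$ to be a sufficiently large power of $\CL$ completes the proof. \qed

\section{Proof of Theorem \ref{T: main}}\label{S: main}

To connect Theorems \ref{T: control} and \ref{T: Fourier}, we approximate $\Lambda_z$ by a short Ramanujan expansion, in the spirit of Heath-Brown \cite{HB85}. Write $J=[\pm X]\setminus\{0\}$.

\begin{lemma}\label{L: approximant}
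Fix $s\ge2$, and let $1\le Q\le\CL^M$. There is a trigonometric polynomial $\Lambda^\sharp$ on $\Z$, whose coefficients have $\ell^1$-norm $\lesssim Q$, such that $|\Lambda^\sharp|\lesssim\tau$ on $J$ and
\[
\norm{(\Lambda_z-\Lambda^\sharp)\one_J}_{U^s}^{2^s}\lesssim Q^{-1/2}.
\]
\end{lemma}

\begin{proof}
By \eqref{E: Brun} over $\Z$, for $y\ne0$ we have $\Lambda_z(y)=\sum_{d\mid y}\lambda_d+O(\CL\eps_0\tau(y)^2)$. Here $\lambda_d\ll\CL$ is supported on squarefree $d\le X^{o(1)}$. The error has $U^s$-norm $\lesssim\eps_0$ by \eqref{E: divisor}. In terms of Ramanujan sums, $\one(d\mid y)=d^{-1}\sum_{q\mid d}c_q(y)$, and so
\[
\sum_{d\mid y}\lambda_d=\sum_q\lambda_q'\frac{c_q(y)}q,\qquad\lambda_q'=\sum_l\frac{\lambda_{ql}}l\ll\CL^2.
\]
Let $\Lambda^\sharp$ be the part of this sum with $q\le Q$. The bound for its coefficients is immediate, and the pointwise bound follows from $|c_q(y)|\le(q,y)$.

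It remains to bound the Gowers norm of the part with $q>Q$. The value at $0$ is negligible, so we work on $[\pm X]$. Expanding the $2^s$th power of the norm gives a sum over tuples $(q_\epsilon)_{\epsilon\in\{0,1\}^s}$ of squarefree numbers. For each tuple we sum the function
\[
\prod_\epsilon\prod_{p\mid q_\epsilon}\Bigl(\one(p\mid y+\epsilon\cdot h)-\frac1p\Bigr)
\]
over the points $(y,h)$ of a convex region. Its period $q=\operatorname{lcm}(q_\epsilon)$ satisfies $Q<q\le X^{o(1)}$. We may therefore replace it by its mean, with a total error of $X^{-1+o(1)}$ after normalization.

The mean factors over the primes $p\mid q$. The factor at $p$ vanishes if $p$ divides exactly one $q_\epsilon$. Otherwise it is at most $4/p^2$ in absolute value, because any two of the forms $y+\epsilon\cdot h$ are independent modulo $p$. At most $\tau(q)^{2^s}$ tuples have least common multiple $q$. The total is thus $\lesssim\sum_{q>Q}\tau(q)^{2^s+2}q^{-2}\ll Q^{-1/2}$.
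\end{proof}

\begin{lemma}\label{L: singular series}
Under the hypotheses of Theorem \ref{T: main}, the product $\mathfrak S$ converges, it is positive if every $\beta_p$ is, and $\prod_{p<z}\beta_p=\mathfrak S+O_M(\CL^{-M})$.
\end{lemma}

\begin{proof}
The ratios $\omega_i/\omega_1$ with $i\in[m]$ span a space of dimension $m>n/2$, so they generate the field $K$. For large $p$, it follows that $\omega_1$ is invertible modulo $p$ and that these ratios generate the $\F_p$-algebra $\CO/p\CO$. Hence, for every ideal $\mathfrak q\mid p$, the images of $\omega_1,\dots,\omega_m$ in $\CO/\mathfrak q$ span a space of dimension at least $\min(2,\dim_{\F_p}\CO/\mathfrak q)$.

Let $n_p$ be the number of prime ideals of norm $p$. Apart from $O(p^{m-2})$ points, the zero set of $F$ modulo $p$ is then a union of $n_p$ pairwise non-parallel hyperplanes. None of them is parallel to $\{\psi_j=0\}$ when $p$ is large. Indeed, the linear part of $\psi_j$ vanishes at a fixed nonzero $\bx\in\Z^m$, and $\sum_ix_i\omega_i$ is invertible modulo $p$. By inclusion--exclusion,
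\[
\beta_p=1+\frac{1-n_p}p+O(p^{-2}).
\]
The lemma follows from the prime ideal theorem for $K$ and for $\Q$, with the classical error term.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T: main}]
Enlarging $X$ by a constant factor, we may assume that it is an integer and that $|\psi_j|\le X$ on $\Omega$. For $\lambda\in\{\Lambda_K,\Lambda^*\}$, write
\[
\mathcal T_\lambda(f_1,\dots,f_t)=\sum_{\bx\in\Omega\cap\Z^m}\lambda(\omega(\bx))\prod_{j=1}^tf_j(\psi_j(\bx)).
\]
By \eqref{E: sieve} with $G=F\psi_1\cdots\psi_t$, and by Lemma \ref{L: singular series},
\begin{equation}\label{E: main term}
\mathcal T_{\Lambda^*}(\Lambda_z,\dots,\Lambda_z)=\mathfrak S\vol(\Omega)+O_M(X^m\CL^{-M}).
\end{equation}
If $t=0$, the result now follows from Theorem \ref{T: Fourier} with $\vartheta=0$. Assume that $t\ge1$, and take $s$ and $c$ from Theorem \ref{T: control} and its variant for $\Lambda^*$.

We first extend those results to functions with $|f_j|\le\tau\one_J$. Let $\eps=\min_j\norm{f_j}_{U^s}+\eps_0$, let $T\ge1$, and let $l=\lceil(t+1)/c\rceil$. Restrict each $f_j$ to the set where $\tau\le T$. By \eqref{E: divisor}, this changes $\mathcal T_\lambda$ by $\lesssim X^m/T$, and it changes each Gowers norm by $\lesssim T^{-l}$. Hence
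\[
\mathcal T_\lambda(f_1,\dots,f_t)\lesssim X^m\bigl(T^{-1}+T^t(\eps+T^{-l})^c\bigr).
\]
For $\eps\le1$, the choice $T=\eps^{-1/l}$ gives
\begin{equation}\label{E: unbounded}
\mathcal T_\lambda(f_1,\dots,f_t)\lesssim X^m\eps^{1/l}.
\end{equation}

Let $Q=\CL^{M'}$, and take $\Lambda^\sharp$ from Lemma \ref{L: approximant}. By that lemma and Theorem \ref{T: Leng}, both $(\Lambda-\Lambda^\sharp)\one_J$ and $(\Lambda_z-\Lambda^\sharp)\one_J$ have $U^s$-norm $\lesssim Q^{-1/2^{s+1}}$. The points at which some $\psi_j$ vanishes contribute at most $X^{m-1+o(1)}$ to the sums below. Replacing one function at a time and applying \eqref{E: unbounded}, we find $c'>0$ such that
\begin{align*}
\mathcal T_{\Lambda_K}(\Lambda,\dots,\Lambda)-\mathcal T_{\Lambda_K}(\Lambda^\sharp,\dots,\Lambda^\sharp)&\lesssim X^mQ^{-c'},\\
\mathcal T_{\Lambda^*}(\Lambda_z,\dots,\Lambda_z)-\mathcal T_{\Lambda^*}(\Lambda^\sharp,\dots,\Lambda^\sharp)&\lesssim X^mQ^{-c'}.
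\end{align*}
Neither $c'$ nor the hidden power of $\CL$ depends on $M'$. So both differences are $O(X^m\CL^{-M})$ once $M'$ is large enough.

Finally, $\prod_j\Lambda^\sharp(\psi_j(\bx))$ is a trigonometric polynomial in $\bx$ whose coefficients have $\ell^1$-norm $\lesssim Q^t$. Theorem \ref{T: Fourier}, applied with an exponent that is large in terms of $M$ and $M'$, gives
\[
\mathcal T_{\Lambda_K}(\Lambda^\sharp,\dots,\Lambda^\sharp)-\mathcal T_{\Lambda^*}(\Lambda^\sharp,\dots,\Lambda^\sharp)\ll X^m\CL^{-M}.
\]
These three estimates and \eqref{E: main term} prove the theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C: prime arguments}]
Apply Theorem \ref{T: main} with $\psi_j(\bx)=x_j$ and $\Omega=[0,X]^m$. The hypothesis says that every $\beta_p$ is positive. Proper prime powers contribute negligibly. For large $M$, so do the points with $\min_jx_j\le X\CL^{-M}$ or $|F(\bx)|\le X^n\CL^{-M}$. Each remaining nonzero term equals $(1+o(1))n\CL^{m+1}$.
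\end{proof}

\end{document}
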